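\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\case}[2]{\medskip\noindent\textbf{[#1]}\ \emph{#2}\ }

\title{Integrable Polynomial Potentials in the Euclidean Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known real polynomial potentials in the plane that are integrable but not
separable have degree three or four. Whether integrals of high order allow
others has been an open question since the 1980s. We prove that there are none
of degree five or more. If such a potential has a second integral, either
polynomial in the momenta or rational, then it separates in Cartesian, polar,
elliptic or parabolic coordinates. The same holds if the Schr\"odinger operator
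has a nontrivial symmetry operator of any order. The proof uses coupling
constant metamorphosis to turn the motion near a straight line orbit into free
or harmonic motion, after which the obstructions of all orders can be evaluated
in closed form.
\end{abstract}

\section{Introduction}

Kalnins, Kress, Miller and Winternitz \cite{KKMW} showed that the quadratically
superintegrable systems on Darboux spaces come from systems on spaces of
constant curvature by letting the energy and a coupling constant trade places.
This exchange is known as coupling constant metamorphosis \cite{HGDR} or the
St\"ackel transform \cite{BKM}. It is normally used to produce integrals of the
motion. Here we use it to rule them out, in a problem about ordinary
integrability in the flat plane.

Let $V(x,y)$ be a real polynomial of degree $k$. We call $V$ \emph{classically
integrable} if
\[
H=\tfrac12(p_x^2+p_y^2)+V(x,y)
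\]
has an integral $F$, functionally independent of $H$, which is either a
polynomial in the momenta with smooth coefficients on some open set, or a
rational function of $x,y,p_x,p_y$. We call $V$ \emph{quantum integrable} if
\[
\hat H=-\tfrac12\hbar^2(\partial_x^2+\partial_y^2)+V(x,y)
\]
commutes, on some connected open set, with a linear differential operator that
has smooth coefficients and is not a polynomial in $\hat H$. In neither case is
the order of the integral bounded.

The problem is to list the integrable polynomials. Searches in the 1980s
\cite{RDG,GDR,H83,H87} found, besides the separable ones, two families with
integrals of order four. Their leading terms are
\begin{equation}\label{exceptions}
\tfrac{16}{3}x^3+xy^2,\qquad 8x^4+6x^2y^2+y^4 .
\end{equation}
No real nonseparable example of higher degree was found. Nakagawa and Yoshida
\cite{NY} settled the case of homogeneous $V$ with an integral of order at most
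four. For integrals of arbitrary order there are the necessary conditions of
Ziglin \cite{Z}, Yoshida \cite{Y} and Morales-Ruiz and Ramis \cite{MR}. With
these, Maciejewski and Przybylska \cite{MP04,MP05} classified the homogeneous
cubics, analysed the quartics, and reduced the generic homogeneous potentials of
each degree to finitely many candidates. Bostan, Combot and Safey El Din
\cite{BCS} turned the conditions into an algorithm and applied it up to degree
nine. These methods treat one degree at a time. We know of no earlier
classification covering all degrees, even for homogeneous potentials.

\begin{theorem}
Let $V$ be a real polynomial of degree $k\ge5$ that is classically or quantum
integrable. After a Euclidean motion, $V$ has one of the following forms.
\begin{enumerate}
\item $V=f(x)+g(y)$.
\item $V=\sum_s c_sQ_s$, where for some constant $d\ge0$
\[
Q_s=\frac{\mu^{s+1}-\nu^{s+1}}{\mu-\nu},\qquad
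\mu+\nu=x^2+y^2+d,\qquad \mu\nu=d\,x^2 .
\]
\item $V=\sum_s c_s\Pi_s$, where
\[
\Pi_s=\frac{u^{2s+2}+(-1)^sv^{2s+2}}{u^2+v^2},\qquad
x=\tfrac12(u^2-v^2),\qquad y=uv .
\]
\end{enumerate}
\end{theorem}

These potentials separate in Cartesian, elliptic (polar if $d=0$) and parabolic
coordinates respectively. Each therefore has a polynomial integral of order at
most two, classically and quantum mechanically \cite{H87}. By
(\ref{exceptions}), the bound $k\ge5$ cannot be lowered.

Section~\ref{sec:ccm} shows that the leading term of $V$ must be of one of four
types, which we call Cartesian, polar, parabolic and icosahedral. The first
three are treated in Sections~\ref{sec:cart}, \ref{sec:polar} and
\ref{sec:parab} according to a common plan.
\begin{enumerate}
\item By coupling constant metamorphosis we write a separable model as a sum of
two one-dimensional systems, and compute the periods of a complex straight line
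orbit.
\item We show that the leading term of $V$ equals the model. Otherwise two
return maps along that orbit would fail to commute.
\item We apply the same test to the terms of lower degree, in descending order.
\end{enumerate}
The icosahedral type arises only for $k=5$, and is excluded in
Section~\ref{sec:ico}.

Several ingredients are borrowed. The passage to leading terms is a form of
Ziglin's lemma \cite{Z}; see also \cite{H87}. The commutation of return maps is
an elementary version of the criteria in \cite{Z,MRS}. Combot \cite{C}
classified the real analytic homogeneous potentials of degree $-1$ by starting
from an extremal direction and showing that the higher variational equations
determine the potential. We follow that strategy for the leading term.

\section{Coupling constant metamorphosis and return maps}\label{sec:ccm}

From now on $k\ge5$, $V$ is integrable in one of the two senses, and the phase
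space variables are complex. We may apply Euclidean motions. We may also
multiply $V$ by a nonzero real constant, since this amounts to a complex
rescaling of the momenta and of $\hbar$.

\subsection{The high energy limit}

Let $V_j$ be the homogeneous part of $V$ of degree $j$, and put
\[
V^\eps=V_k+\eps V_{k-1}+\dots+\eps^kV_0,\qquad
H^\eps=\tfrac12(p_x^2+p_y^2)+V^\eps .
\]
Dividing the coordinates by $\eps$ and the momenta by $\eps^{k/2}$ takes the
trajectories of $H^\eps$ with energy $\frac12$ to those of $H$ with energy
$\frac12\eps^{-k}$. The energy of $H$ has thus become a coupling constant.

Give $x,y$ weight $2$ and $p_x,p_y$ weight $k$. The \emph{leading form} of a
polynomial is its part of highest weight, and that of a quotient is the quotient
of the leading forms. The leading form of $H$ is $H^0$.

\begin{lemma}\label{lem:lead}
In the classical case $H$ has a rational integral independent of $H$. In the
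quantum case there is a polynomial $F^\eps$ in $x,y,p_x,p_y,\eps^{1/2}$ with
$\{H^\eps,F^\eps\}=O(\eps^{k+2})$, such that $F^0$ is weighted homogeneous and
independent of $H^0$. In both cases $H^0$ has a rational integral independent of
$H^0$.
\end{lemma}

\begin{proof}
Let $F$ be an integral polynomial in the momenta, or the Weyl symbol of the
symmetry operator. Let $F_s$ be its part of degree $s$ in the momenta. The
commutation relation expresses $(p_x\partial_x+p_y\partial_y)F_s$ through $V$
and the $F_{s'}$ with $s'>s$. If these are polynomials, then all sufficiently
high derivatives of $F_s$ in $x,y$ are Killing tensors of the plane, and hence
polynomials. By descending induction $F$ is a polynomial in all four variables.

In the classical case write $F=N/D$ with $N,D$ polynomials. The $(n+1)^2$
integrals $H^sF^l$, $0\le s,l\le n$, are linearly independent. Each is $D^{-n}$
times a polynomial of weight $O(n)$. For large $n$, two of their linear
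combinations therefore have the same weight and nonproportional leading forms.
The ratio of these forms is a nonconstant integral of $H^0$ of weight zero. It
is independent of $H^0$, which has weight $2k$.

In the quantum case, the corrections to $\{H,F\}$ in the Moyal bracket lower the
weight by at least a further $2(k+2)$. So the rescaled symbol $F^\eps$,
normalised to have the leading form $F^0$ as its value at $\eps=0$, satisfies
$\{H^\eps,F^\eps\}=O(\eps^{k+2})$. If $F^0$ depends on $H^0$, then homogeneity
and the irreducibility of $H^0$ give $F^0=c(H^0)^l$. Subtracting $c\hat H^l$
from the operator lowers its weight. After finitely many such steps $F^0$ is
independent of $H^0$.
\end{proof}

\subsection{The four types of leading term}

Rotate the axes so that $|V_k|$ attains its maximum on the unit circle at
$(1,0)$. Then
\[
V_k=c\left(x^k+\tfrac12k\lambda\,x^{k-2}y^2+O(y^3)\right),\qquad c\ne0 .
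\]
The second derivative of $V_k$ along the circle at this point is
$ck(\lambda-1)$, so $\lambda\le1$.

We use the following theorem of Morales-Ruiz and Ramis \cite{MR}. \emph{If
$k\ge5$ and $H^0$ has a meromorphic integral independent of $H^0$, then for some
integer $n$
\[
\lambda=n+\frac k2n(n-1)\qquad\text{or}\qquad
\lambda=\frac{k-1}{2k}+\frac k2n(n+1),
\]
or else $k=5$ and
\[
\lambda=-\frac9{40}+\frac5{18}(1+3n)^2\qquad\text{or}\qquad
\lambda=-\frac9{40}+\frac1{10}(2+5n)^2 .
\]}
The values not exceeding $1$ are the three in Table~\ref{tab} and
\begin{equation}\label{icovalues}
k=5,\qquad \lambda=\tfrac{19}{360},\ \tfrac{319}{360},\ \tfrac7{40},\
\tfrac{27}{40}.
\end{equation}
The values (\ref{icovalues}) define the icosahedral type. For the other three
types we normalise $V$ so that $V_k=U_k+O(y^3)$, where $U_k$ is the \emph{model}
in the table and $r^2=x^2+y^2$. For the parabolic type this uses
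\begin{equation}\label{Pi}
\Pi_s=(2x)^s+(s-1)(2x)^{s-2}y^2+O(y^4).
\end{equation}

\begin{table}[ht]
\caption{The separable models and their metamorphoses.}\label{tab}
\begin{center}\small
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
Type & $\lambda$ & $2U_k$ & $x\pm iy$ & $\sigma$ & $2A(u)$ & $2B(v)$\\
\hline
Cartesian & $0$ & $x^k+cy^k$ & $u\pm iv$ & $1$ & $u^k-1$ & $cv^k$\\
polar & $1$ & $r^k$ & $e^{u\pm iv}$ & $e^{2u}$ & $e^{(k+2)u}-e^{2u}$ & $0$\\
parabolic & $\frac{k-1}{2k}$ & $\Pi_k$ & $\frac12(u\pm iv)^2$ & $u^2+v^2$
 & $u^{2k+2}-u^2$ & $(-1)^kv^{2k+2}-v^2$\\
\hline
\end{tabular}
\end{center}
\end{table}

\subsection{The metamorphosis}

In the coordinates of Table~\ref{tab} the metric is $\sigma(du^2+dv^2)$. In the
polar case $u$ is taken modulo $2\pi i$. Multiplying the equation $H^\eps=E$ by
$\sigma$ makes $E$ the coupling constant of the potential $-\sigma$ in a new
flat system. With $E=\frac12$ this system is
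\begin{equation}\label{meta}
\tfrac12p_u^2+A(u)+h+\sigma(V^\eps-U_k)=0,\qquad h=\tfrac12p_v^2+B(v).
\end{equation}
It has the same trajectories, with time $d\tau=dt/\sigma=du/p_u$.

For $\eps=0$ the set $v=p_v=0$ is a trajectory. Let $C$ be this complex curve
with the points where $p_u=0$ or $\sigma=0$ removed. In the time $t$, the
linearised transverse motion along $C$ is in general governed by a
hypergeometric equation. In the time $\tau$ it is
\begin{equation}\label{nve}
\frac{d^2\xi}{d\tau^2}=0\quad\text{(Cartesian, polar)},\qquad
\frac{d^2\xi}{d\tau^2}=\xi\quad\text{(parabolic)}.
\end{equation}
This simplification is what makes all orders computable.

\subsection{Return maps}

Near $C$ solve the energy equation for $p_u=-K(u,v,p_v,\eps)$. With $u$ as the
time, $(v,p_v)$ obeys Hamilton's equations with Hamiltonian $K$. Fix a base
point on $C$. Continuation along a loop $\gamma$ in $C$ gives a germ of an area
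preserving map $\phi_\gamma$ of the $(v,p_v)$ plane, holomorphic in $\eps$. For
$\eps=0$ it fixes the origin. We call $\gamma$ \emph{unipotent} if the linear
part of this map is unipotent. The same definitions apply to the icosahedral
type, with $(u,v)=(x,y)$.

Below, $X_P$ is the Hamiltonian vector field of $P$, and $O(m)$ denotes terms of
degree at least $m$ in $(v,p_v)$.

\begin{lemma}\label{lem:commute}
If $\gamma_1,\gamma_2$ are unipotent, then $\phi_{\gamma_s}=\exp X_{P_s}$ with
$P_s\in\CC[[v,p_v,\eps]]$, and $\{P_1,P_2\}\equiv0\pmod{\eps^{k+2}}$. In
particular the two maps commute modulo $\eps^{k+2}$.
\end{lemma}

\begin{proof}
Regard $\phi_{\gamma_s}$ as a unipotent germ in the three variables
$v,p_v,\eps$. It equals $\exp X$ for a formal vector field $X$, and the Taylor
coefficients of $\exp(nX)$ are polynomials in $n$. Whatever is preserved for all
integers $n$ is therefore preserved by $X$. Applying this to $\eps$ and to the
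area form gives $X=X_{P_s}$.

In the classical case, the points $(v,p_v,\eps^{1/2})$ with $\eps\ne0$
parametrise a hypersurface transverse to the flow of $H$, on which
$H=\frac12\eps^{-k}$. The polar set of the rational integral is invariant under
the flow, so the integral restricts to a meromorphic germ $F$. This germ is
invariant under all return maps. It depends on $(v,p_v)$ because the integral is
independent of $H$. Clearing denominators and arguing as above, we get
$\{F,P_s\}=0$.

In the quantum case let $F$ be the restriction of $F^\eps$. It is invariant
modulo $\eps^{k+2}$, so $\{F,P_s\}\equiv0$ modulo $\eps^{k+2}$. It is
nonconstant at $\eps=0$, since otherwise homogeneity would make $F^0$ a function
of $H^0$.

In both cases the result follows from the identity
\[
\{P_1,P_2\}\,dF+\{P_2,F\}\,dP_1+\{F,P_1\}\,dP_2=0
\]
for functions of the two variables $v,p_v$.
\end{proof}

For the model itself $h$ is conserved, and the return map is the time one flow
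of
\begin{equation}\label{twist}
S_\gamma(h)=\oint_\gamma K\,du
=\text{const}+h\oint_\gamma d\tau
+\frac{h^2}2\oint_\gamma\frac{d\tau}{p_u^2}+O(h^3).
\end{equation}
We shall compare $V$ with a separable potential $U$ in two situations.
\begin{enumerate}
\item[(i)] We put $\eps=0$, $U=U_k$, $W=V_k-U_k$ and $j=k$.
\item[(ii)] We already know that $V_k=U_k$. Then $U$ is a potential from the
Theorem with leading term $U_k$, and $W$ is the leading term of $V-U$, of degree
$j<k$.
\end{enumerate}
Let $\psi_\gamma$ be the return maps of $U$. They satisfy
Lemma~\ref{lem:commute} as well. If $W\ne0$, write
\[
\sigma W=\rho(u)\,v^m+O(v^{m+1}),\qquad \rho\ne0,\qquad
M_\gamma=\oint_\gamma\rho(u)\,\xi^m\,d\tau .
\]
Here $\xi$ is the solution of (\ref{nve}) with initial values $(v,p_v)$, so
$M_\gamma$ is a form of degree $m$. In situation (i) we have $m\ge3$. To first
order, $W$ changes $K\,du$ by $\sigma W\,d\tau$. Variation of constants gives
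\begin{align}
\psi_\gamma^{-1}\phi_\gamma&=\id+X_{M_\gamma}+O(m)&&\text{in (i)},\label{var1}\\
\psi_\gamma^{-1}\phi_\gamma&=\id+\eps^{k-j}X_{\mathcal M_\gamma}+O(\eps^{k-j+1})
&&\text{in (ii)}.\label{var2}
\end{align}
The function $\mathcal M_\gamma=M_\gamma+O(m+1)$ is the integral of
$\sigma W\,d\tau=W\,dt$ along the trajectory of the model that lies over
$\gamma$.

\begin{lemma}\label{lem:periods}
Consider the Cartesian or polar type. In situation \textup{(ii)},
$\mathcal M_\gamma$ is constant for every commutator
$\gamma=\gamma_1\gamma_2\gamma_1^{-1}\gamma_2^{-1}$. In either situation, if
$m\ge1$, the classes of $d\tau$ and $\rho\,d\tau$ in $H^1(C,\CC)$ are linearly
dependent.
\end{lemma}

\begin{proof}
Here $\xi=a+b\tau$, where $(a,b)$ are the initial values and $\tau=0$ at the
base point. So all loops are unipotent. By Lemma~\ref{lem:commute},
$\phi_\gamma\equiv\psi_\gamma\equiv\id$ modulo $\eps^{k+2}$ for a commutator
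$\gamma$. By (\ref{var1}) and (\ref{var2}), $M_\gamma=0$ when $m\ge1$, and in
(ii) $\mathcal M_\gamma$ is constant. The coefficient of $a^{m-1}b$ in
$M_\gamma$ is $m$ times
\begin{equation}\label{det}
\oint_\gamma\tau\rho\,d\tau=
\oint_{\gamma_1}d\tau\oint_{\gamma_2}\rho\,d\tau
-\oint_{\gamma_2}d\tau\oint_{\gamma_1}\rho\,d\tau .
\end{equation}
This vanishes for all $\gamma_1,\gamma_2$ only if the two classes are dependent.
\end{proof}

\section{Potentials of Cartesian type}\label{sec:cart}

\subsection{The model and its periods}

Here $\tau=t$, and $C$ is the curve $p_x^2=1-x^k$ with some points removed. The
classes
\begin{equation}\label{basis}
[x^s\,dt]=[x^s\,dx/p_x],\qquad 0\le s\le k-2,
\end{equation}
are the standard basis for the cohomology of this affine hyperelliptic curve.
They remain independent after points are removed.

\subsection{Integrability for potentials of Cartesian type}

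\case{A}{The leading term.}
Choose $c$ so that $W=V_k-U_k$ has no term $y^k$. If $W\ne0$, its lowest term in
$y$ is a multiple of $x^sy^m$ with $m\ge3$ and $1\le s\le k-3$. By
(\ref{basis}) this contradicts Lemma~\ref{lem:periods}. Hence $V_k=U_k$.

\case{B}{The lower terms.}
Let $U$ be the sum of the monomials of $V$ that involve at most one variable. If
$V\ne U$, the lowest term of $W$ in $y$ is a multiple of $x^sy^m$ with
$s,m\ge1$ and $s+m\le k-1$. Then $1\le s\le k-2$, and we have the same
contradiction. Hence $V=f(x)+g(y)$.

\section{Potentials of polar type}\label{sec:polar}

\subsection{The model and its periods}

Put $r=e^u$, $\theta=v$ and $p=dr/dt$, and let $(a,b)$ be the initial values of
$(\theta,p_\theta)$. Along a trajectory of the model
\[
p^2=1-r^k-\frac{b^2}{r^2},\qquad
\frac{dp}{dt}=-\frac k2r^{k-1}+\frac{b^2}{r^3},\qquad
\frac{d\theta}{dt}=\frac b{r^2}.
\]
The curve $C$ corresponds to $b=0$. On it, the differential of $r^lp$ gives
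\begin{equation}\label{red0}
l\,[r^{l-1}dt]=\left(l+\tfrac k2\right)[r^{l+k-1}dt].
\end{equation}
Taking $l=-1$ shows that $[d\tau]=[r^{-2}dt]$ is a nonzero multiple of
$[r^{k-2}dt]$.

Call an integer $s$ \emph{good} if $[r^sdt]$ and $[d\tau]$ are independent. By
(\ref{basis}), and by (\ref{red0}) with $l=1,-2,-3,3$, the following are good:
\begin{equation}\label{good}
0\le s\le k-3;\qquad s=k;\qquad s=-3;\qquad s=-4\ \ (k\ne6);\qquad
s=8\ \ (k=6).
\end{equation}

Over a commutator $\gamma$ the trajectories of the model close up. For an
integer $n\ne0$ put
\[
J_{s,n}(b)=\oint_\gamma r^se^{in(\theta-a)}\,dt .
\]
The coefficient of $inb$ in the Taylor series of $J_{s,n}$ is the determinant
(\ref{det}) with $\rho\,d\tau=r^sdt$. So \emph{if $s$ is good, then
$J_{s,n}\not\equiv0$ for a suitable $\gamma$.} Integrating the differentials of
\[
e^{in\theta}\qquad\text{and}\qquad
e^{in\theta}\left(r^lp-\frac{inb}{l-1}\,r^{l-1}\right),\quad l\ne1,
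\]
gives $J_{-2,n}=0$ and
\begin{equation}\label{red}
l\,J_{l-1,n}-\left(l+\tfrac k2\right)J_{l+k-1,n}
+b^2\,\frac{n^2-(l-1)^2}{l-1}\,J_{l-3,n}=0 .
\end{equation}

In situation (ii) write $W=r^j\sum_n f_ne^{in\theta}$, where $|n|\le j$ and
$n\equiv j\pmod2$. The part of $\mathcal M_\gamma$ that depends on $a$ is
$\sum_{n\ne0}f_ne^{ina}J_{j,n}(b)$. Lemma~\ref{lem:periods} therefore gives
\begin{equation}\label{modes}
f_n\,J_{j,n}\equiv0\qquad\text{for all $n\ne0$ and all commutators $\gamma$}.
\end{equation}

\subsection{Integrability for potentials of polar type}

\case{A}{The leading term.}
If $W=V_k-\frac12r^k$ is not zero, then $\rho\,d\tau$ is a nonzero multiple of
$r^kdt$. Since $k$ is good, this contradicts Lemma~\ref{lem:periods}. Hence
$V_k=\frac12r^k$, and $k$ is even.

\case{B}{The terms of degree $k-1$.}
Take $U=\frac12r^k$. Formula (\ref{red}) with $l=0$ reads
\[
\tfrac k2J_{k-1,n}=b^2(1-n^2)J_{-3,n}.
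\]
By (\ref{good}) and (\ref{modes}), only $n=\pm1$ can occur in $V_{k-1}$. So
$V_{k-1}$ is $r^{k-2}$ times a linear form, and a translation makes
$V_{k-1}=0$.

\case{C}{The terms of degree $k-2$, for $k\ne6$.}
Keep the same $U$. Formula (\ref{red}) with $l=-1$ reads
\[
(k-2)J_{k-2,n}=b^2(4-n^2)J_{-4,n}.
\]
So only $n=0,\pm2$ can occur, and $V_{k-2}$ is $r^{k-4}$ times a quadratic form.

\case{D}{The terms of degree $4$, for $k=6$.}
The same conclusion holds, but the modes $n=\pm4$ are obstructed only at second
order. Put $z=x+iy$ and $\bar z=x-iy$, and suppose that $z^4$ occurs in $V_4$.
Choose a commutator $\gamma$ with $J_{8,8}\not\equiv0$.

Expand $\phi_\gamma-\id$ in the Fourier coefficients of the $\eps^{6-j}V_j$. By
rotational symmetry, a product of coefficients of modes $n_1,n_2,\dots$ is
multiplied by $e^{i(n_1+n_2+\cdots)a}$ and a function of $b$. Recall that
$V_5=0$. The terms in $\eps^2e^{4ia}$ and $\eps^4e^{8ia}$ then come only from
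the coefficient of $z^4$ and from its square. Both terms vanish by
Lemma~\ref{lem:commute}. Hence the complex potential $\frac12(r^6+\beta z^4)$,
with $\beta$ a parameter, has return map $\id+O(\beta^3)$ along $\gamma$.

For this potential, with dots denoting $d/dt$,
\[
\ddot z=-3z^3\bar z^2,\qquad
\ddot{\bar z}=-3z^2\bar z^3-4\beta z^3,\qquad
\dot z\dot{\bar z}+r^6+\beta z^4=1 .
\]
Put $R=\bar z\dot z$ and $L=z\dot{\bar z}-\bar z\dot z$. Then
\begin{align*}
\dot L&=-4\beta z^4,&
(\dot z^4+3z^4R^2)^{\cdot}&=6z^4R(1-4r^6-\beta z^4),\\
(z^5\bar z)^{\cdot}&=z^4(6R+L),&
(z^8\bar z^4)^{\cdot}&=4z^4r^6(3R+L),\\
(z^9\bar z)^{\cdot}&=z^8(10R+L),&
(z^5\dot{\bar z})^{\cdot}&=z^4(5-8r^6-9\beta z^4).
\end{align*}
The function
\[
G=\dot z^4+3z^4R^2+2z^8\bar z^4-z^5\bar z+Lz^5\dot{\bar z}+\beta z^9\bar z
\]
therefore satisfies $\dot G=4Lz^4-12\beta Lz^8$, so that
\[
\frac d{dt}\left(L^2+2\beta G\right)=-24\beta^2Lz^8 .
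\]
Integrate this over $\gamma$. The left side gives $O(\beta^3)$. On the right,
$L=-2ib$ at $\beta=0$, so the terms in $\beta^2$ give
$b\,e^{8ia}J_{8,8}(b)=0$. This is a contradiction. Thus $z^4$ does not occur,
and since $V$ is real neither does $\bar z^4$.

\case{E}{The terms of degree $j\le k-3$.}
By [C] and [D], after a rotation $V_{k-2}=r^{k-4}(c\,r^2-c'x^2)$ with $c'\ge0$.
Now
\[
Q_s=r^{2s}+d\,r^{2s-4}\left(s\,r^2-(s-1)x^2\right)+\text{terms of lower degree}.
\]
So for a suitable $d\ge0$, some combination $U$ of $Q_{k/2}$ and $Q_{k/2-1}$
agrees with $V$ in all degrees greater than $k-3$. Every $j$ with
$0\le j\le k-3$ is good. By (\ref{modes}), the leading term of $V-U$ is a
multiple of $r^j$, with $j$ even. We absorb it by adding a multiple of $Q_{j/2}$
to $U$, and repeat. This ends with $V=\sum c_sQ_s$.

\section{Potentials of parabolic type}\label{sec:parab}

\subsection{The model and its periods}

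Along $C$ we have
\[
u=(\cosh k\tau)^{-1/k},\qquad p_u=-u\tanh k\tau,\qquad
\xi=ae^\tau+be^{-\tau}.
\]
We use $(a,b)$ as linear coordinates in the $(v,p_v)$ plane, so that
$h=-2ab+O(3)$.

Put $w=e^{2k\tau}$. Let $\ell_0$ and $\ell_1$ be the standard loops round $w=0$
and $w=-1$, chosen to avoid $w=1$, and set
\[
\gamma_1=\ell_0\ell_1\ell_0^{-1}\ell_1^{-1},\qquad
\gamma_2=\ell_0\gamma_1\ell_0^{-1}.
\]
Along both, $\log w$ and $\log(1+w)$ return to their initial values, and hence
so do $u$, $p_u$ and $\tau$. They are loops in $C$ whose return maps have
trivial linear part.

For integers $n,l$ put $n_\pm=\frac12(n\pm l)$. The form $u^ne^{l\tau}d\tau$ is
a constant multiple of $w^{n_+/k}(1+w)^{-n/k}dw/w$. Pochhammer's formula
\cite[\S12.43]{WW} gives
\begin{equation}\label{poch}
\begin{split}
\oint_{\gamma_1}u^ne^{l\tau}d\tau
&=\frac{\text{nonzero constant}}
{\Gamma(1-n_+/k)\,\Gamma(1-n_-/k)\,\Gamma(n/k)},\\
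\oint_{\gamma_2}u^ne^{l\tau}d\tau
&=e^{2\pi in_+/k}\oint_{\gamma_1}u^ne^{l\tau}d\tau .
\end{split}
\end{equation}
For $n>0$ these periods vanish exactly when $n_+$ or $n_-$ is a positive
multiple of $k$.

Let $\kappa_s=\oint_{\gamma_s}d\tau/p_u^2$. The identity
\[
\frac d{d\tau}\left(u^{-2}\coth k\tau\right)=(k+2)u^{-2}-\frac k{p_u^2}
\]
reduces $\kappa_s$ to the case $(n,l)=(-2,0)$ of (\ref{poch}). Therefore
\begin{equation}\label{kappa}
\kappa_1\ne0,\qquad \kappa_2=e^{-2\pi i/k}\kappa_1 .
\end{equation}
By (\ref{twist}) the return maps of the model are generated by
$S_s=\frac12\kappa_sh^2+O(h^3)$.

Suppose that the lowest term of $W$ in $y$ is a nonzero multiple of
$x^{j-m}y^m$, with $1\le m\le j$. Then $\rho$ is a multiple of $u^n$, where
$n=2j+2-m>0$. The coefficient of $a^{(m+l)/2}b^{(m-l)/2}$ in
$M_s=M_{\gamma_s}$ is a nonzero multiple of the period (\ref{poch}), with a
factor that is the same for $s=1,2$.

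Bracketing with $S_s$ raises degrees by at least two. Hence (\ref{var1}),
(\ref{var2}) and the Campbell--Hausdorff formula give
\begin{align*}
P_s&=S_s+M_s+O(m+1)&&\text{in (i)},\\
P_s&=P_s^U+\eps^{k-j}\bigl(M_s+O(m+1)\bigr)+O(\eps^{k-j+1})&&\text{in (ii)}.
\end{align*}
Here $P_s^U$ generates $\psi_{\gamma_s}$, and equals $S_s$ at $\eps=0$.

In (ii), take the coefficient of $\eps^{k-j}$ in
$\{P_1,P_2\}-\{P_1^U,P_2^U\}$, which vanishes by Lemma~\ref{lem:commute}. In
(i), take $\{P_1,P_2\}$ itself and assume $m\ge5$, so that $\{M_1,M_2\}$ has
degree greater than $m+2$. In both cases the terms of degree $m+2$ give
\[
\{ab,\ \kappa_1M_2-\kappa_2M_1\}=0 .
\]
So $\kappa_1M_2-\kappa_2M_1$ contains no monomial with $l\ne0$. Applying
(\ref{poch}) and (\ref{kappa}) to $l$ and to $-l$, we obtain the following
condition.
\begin{quote}
$(\ast)$ For each nonzero $l\in\{m,m-2,\dots,-m\}$, either one of $n_\pm$ is a
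positive multiple of $k$, or $n_+\equiv n_-\equiv-1\pmod k$.
\end{quote}

\subsection{Integrability for potentials of parabolic type}

\case{A}{The leading term, $m=3$ or $4$.}
For $l=m$ we have $(n_+,n_-)=(k+1,\,k+1-m)$. So $a^m$ and $b^m$ both occur in
$M_1$, and they do not occur in the quartic part of $S_s$. The lowest terms of
$P_1$ and $P_2$ are therefore forms of degree $m$. They commute, so they are
proportional. But on passing from $\gamma_1$ to $\gamma_2$, the coefficients of
$a^m$ and $b^m$ are multiplied by $e^{2\pi i/k}$ and $e^{2\pi i(1-m)/k}$. These
factors differ, because $k$ does not divide $m$. This is a contradiction.

\case{B}{The leading term, $5\le m\le k$.}
For $l=m$, neither $k+1$ nor $k+1-m$ is a multiple of $k$, and
$k+1\not\equiv-1\pmod k$. This contradicts $(\ast)$. Together with [A] it proves
that $V_k=\frac12\Pi_k$.

\case{C}{The terms of degree $k-1$.}
By (\ref{Pi}), modulo $y^3$,
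\begin{align*}
\Pi_{k-1}&\equiv(2x)^{k-1}+(k-2)(2x)^{k-3}y^2,\\
\partial_x\Pi_k&\equiv2k(2x)^{k-1}+2(k-1)(k-2)(2x)^{k-3}y^2,\\
\partial_y\Pi_k&\equiv2(k-1)(2x)^{k-2}y .
\end{align*}
These are linearly independent. So after a translation we can choose
$U=\frac12\Pi_k+c_{k-1}\Pi_{k-1}$ such that the part of $V-U$ of degree $k-1$ is
divisible by $y^3$. If this part is not zero, then $3\le m\le k-1$. For
$l=m-2$ we get $(n_+,n_-)=(k-1,\,k+1-m)$, with $2\le n_-\le k-2$. This
contradicts $(\ast)$.

\case{D}{The terms of degree $j\le k-2$.}
Suppose $U=\sum c_s\Pi_s$ agrees with $V$ in all degrees above $j$. Adjust $c_j$
so that $V-U$ has no term $x^j$. If $V-U$ still has degree $j$, then
$1\le m\le j$. For $l=m$ we get $(n_+,n_-)=(j+1,\,j+1-m)$. These are distinct
integers between $1$ and $k-1$, which contradicts $(\ast)$. By descending
induction $V=\sum c_s\Pi_s$.

\section{Potentials of icosahedral type}\label{sec:ico}

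It remains to exclude the values (\ref{icovalues}). We put $\eps=0$ and write
\[
V_5=\tfrac12x^5+\tfrac12q\,y^2+c_3x^2y^3+c_4xy^4+c_5y^5,\qquad
q=\tfrac52\lambda x^3 .
\]

\subsection{The straight line orbit and its periods}

The orbit is the affine curve $\bar C$ given by $p^2=1-x^5$, where $p=\dot x$.
The linearised equation is $\ddot\xi+q\xi=0$. In the variable $x^5$ it is
hypergeometric \cite{Y}, with exponent differences $\frac15$, $\frac12$ and
\[
\tfrac1{10}\sqrt{9+40\lambda}=\tfrac13,\ \tfrac23,\ \tfrac25,\ \tfrac35 .
\]
By Schwarz's list its projective monodromy group is $A_5$. The curve $\bar C$ is
an abelian cover of the $x^5$ line, and $A_5$ is perfect. So the linear parts of
the return maps form the binary icosahedral group $\mathcal G\subset SL_2(\CC)$.

Call a loop \emph{trivial} if its return map has trivial linear part. At
infinity there are solutions $\xi\sim x^{e_\pm}$, where
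\[
e_+=\tfrac1{12},\ \tfrac{11}{12},\ \tfrac14,\ \tfrac34,\qquad
e_-=-\tfrac32-e_+ .
\]

\begin{lemma}\label{lem:ico}
Let $m=3$ or $4$, and let $f(x)\ne0$ be a polynomial of degree less than
$\frac32(m+1)$. Then $\oint_\gamma f\xi^m\,dt\ne0$ for some solution $\xi$ and
some trivial loop $\gamma$.
\end{lemma}

\begin{proof}
Suppose all these periods vanish. The solutions $\xi$ are regular functions on a
finite unramified Galois cover of $\bar C$, and there the forms $f\xi^mdt$ have
regular primitives. Averaging over the covering group gives
$g_0,\dots,g_m\in\CC[x,p]$ such that
\[
f\xi^m=\frac d{dt}\sum_{s=0}^m g_s\,\xi^{m-s}\dot\xi^s
\qquad\text{for all }\xi .
\]
Comparing coefficients, with $g_{-1}=g_{m+1}=0$, gives
\[
\dot g_s+(m-s+1)g_{s-1}-(s+1)q\,g_{s+1}=f\,\delta_{s0}.
\]
Eliminating all but $g=g_m$ leaves $\mathcal L_mg=(-1)^mm!\,f$. Here
$\mathcal L_m$ is the monic operator of order $m+1$ in $d/dt$ that annihilates
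all products of $m$ solutions.

The substitution $p\mapsto-p$ multiplies $\mathcal L_m$ by $(-1)^{m+1}$. So we
may take $g\in\CC[x]$ for $m=3$, and $g\in p\,\CC[x]$ for $m=4$. Then
$g\sim x^\delta$ at infinity, where $\delta\in\{0,1,2,\dots\}$ for $m=3$ and
$\delta\in\{\frac52,\frac72,\dots\}$ for $m=4$.

The function $\mathcal L_mg$ grows like $x^{\delta+3(m+1)/2}$, which is faster
than $f$, unless $\delta$ is one of the exponents
\[
se_++(m-s)e_-=(2s-m)e_+-\tfrac32(m-s),\qquad 0\le s\le m .
\]
For $m=3$ these have denominator $4$ or $12$. For $m=4$ the largest is
$\frac13$, $\frac{11}3$, $1$ or $3$, and the others are less than $1$. None of
them equals $\delta$, which is a contradiction.
\end{proof}

\subsection{Nonintegrability for potentials of icosahedral type}

Let $\gamma$ be trivial, with $\phi_\gamma=\exp X_P$ and $P=O(3)$. Every
conjugate of $\gamma$ is trivial too. By Lemma~\ref{lem:commute}, $P$ commutes
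with $P\circ\phi_{\gamma'}$ for every loop $\gamma'$. The lowest term of $P$ is
therefore a semi-invariant of $\mathcal G$. This group has no semi-invariants of
degree $3$ or $4$, so $P=O(5)$.

\case{A}{The cubic terms.}
The cubic part of $P$ is $c_3\oint_\gamma x^2\xi^3dt$. By Lemma~\ref{lem:ico},
$c_3=0$.

\case{B}{The quartic terms.}
Expanding $K$ now shows that the quartic part of $P$ is
\[
\oint_\gamma\left(c_4x\,\xi^4+\frac{\eta^2}{2p^2}\right)dt,\qquad
\eta=\tfrac12(\dot\xi^2+q\xi^2).
\]
Write $\equiv$ for equality modulo derivatives of functions that are single
valued along $\gamma$. We have
\[
\frac d{dt}\frac xp=\frac5{2p^2}-\frac32,\qquad
\dot\eta=\frac{3p}{2x}\,q\xi^2,\qquad
\dot\xi^4\equiv3q\xi^2\dot\xi^2\equiv\left(q^2+\tfrac14\ddot q\right)\xi^4 .
\]
It follows that
\[
\frac{5\eta^2}{2p^2}\equiv\tfrac32\eta^2-3q\xi^2\eta
=\tfrac38\left(\dot\xi^4-2q\xi^2\dot\xi^2-3q^2\xi^4\right)
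\equiv\tfrac1{32}\left(\ddot q-32q^2\right)\xi^4 .
\]
Here $\ddot q=\frac52\lambda\left(6x-\frac{27}2x^6\right)$ and $\lambda>0$, so
$\ddot q-32q^2$ has degree exactly $6$. The quartic part of $P$ is thus
$\oint_\gamma f\xi^4dt$, with $f$ of degree $6$ whatever the value of $c_4$. By
Lemma~\ref{lem:ico} it cannot vanish for every trivial loop. This contradiction
excludes the icosahedral type and completes the proof of the Theorem.

\section{Conclusion}

For real polynomial potentials of degree at least five in the plane, classical
integrability, quantum integrability and separability are equivalent. In
particular the homogeneous ones are, up to rotation, $\alpha x^k+\beta y^k$ and
the multiples of $r^k$ and $\Pi_k$. This removes the restriction on the order of
the integral from the real case of \cite{NY}. The classical and quantum answers
agree because quantum corrections first appear at order $\eps^{k+2}$, whereas
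every obstruction we used appears by order $\eps^{k-1}$.

The period formulae also account for the quartic exception. Take $k=4$ and
$V_4=\frac12(\Pi_4+cy^4)$ in Section~\ref{sec:parab}. Differentiating
$u^{-2}\tanh4\tau$ gives $\oint u^6d\tau=-\oint u^{-2}d\tau$, so the coefficient
of $a^2b^2$ in $P_s$ is
\[
3(1-c)\oint_{\gamma_s}u^{-2}d\tau .
\]
The quartic parts of $P_1$ and $P_2$ are then proportional exactly when $c=0$ or
$c=1$. The second value gives $V_4=8x^4+6x^2y^2+y^4$, the potential in
(\ref{exceptions}).

Three questions are left open. We have not classified the potentials of degree
three and four, for which \cite{MP04,MP05} treat the leading terms. We have not
treated complex potentials, for which the extremal direction of
Section~\ref{sec:ccm} is unavailable. Finally, we have not considered
transcendental meromorphic integrals of nonhomogeneous potentials, which need
not have a high energy limit.

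\end{document}
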